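\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{maintheorem}[conjecture]{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\ko}{\mathbf k}
\newcommand{\K}{\mathbf K}
\newcommand{\bK}{\overline{\mathbf K}}
\newcommand{\T}{\mathscr T}
\newcommand{\bT}{\overline{\mathscr T}}
\newcommand{\cA}{\mathscr A}
\newcommand{\cU}{\mathscr U}
\newcommand{\Seed}{\mathscr S}
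\newcommand{\shc}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\oGr}{\overline{\mathrm{Gr}}}
\newcommand{\Jex}{J_{\mathrm{ex}}}
\newcommand{\Jfr}{J_{\mathrm{fr}}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\ve}{\varepsilon}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\lt}{lt}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Monoidal cluster structures on Coulomb branches]
{Monoidal cluster structures on Coulomb branches with arbitrary matter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a reductive group and $N$ an arbitrary representation of $G$.
After a suitable enlargement of the center of $G$, we prove that every quantum
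cluster monomial of the BPS quiver of $(G,N)$ is the class of a real simple
Koszul-perverse coherent sheaf. The quantized $K$-theoretic Coulomb branch lies
between the quantum cluster algebra and the quantum upper cluster algebra, and it
equals the latter when the summands of $N$ are minuscule. As a consequence, its
canonical basis has positive Laurent expansions in all seeds.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A monoidal categorification of a cluster algebra realizes the cluster monomials as
classes of simple objects of an abelian monoidal category (\cite{HL}).
Kang, Kashiwara, Kim and Oh constructed one for the quantum unipotent coordinate
algebra $A_q(\mathfrak n(w))$ from symmetric quiver Hecke algebras
(\cite{KKKO1,KKKO2,KKKO}). Their argument rests on the theory of renormalized
r-matrices and on two inputs special to that example. The Grothendieck ring is known
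in advance to be a cluster algebra, and the first mutations of one seed are
constructed by hand.

Gauge theory supplies a large family of categories with r-matrices.
To a complex connected reductive group $G$ and a finite-dimensional representation
$N$, Braverman, Finkelberg and Nakajima attached a space $\mathcal R_{G,N}$ whose
equivariant $K$-theory is a convolution algebra $\K_N$, the {\em quantized
$K$-theoretic Coulomb branch} (\cite{BFN}). Cautis and Williams showed that $\K_N$ is the
Grothendieck ring of a rigid monoidal category $\shc_N$ with renormalized r-matrices,
the category of {\em Koszul-perverse coherent sheaves} (\cite{CW23}).
Its simple objects give a canonical basis of $\K_N$. On the other hand, the pair
$(G,N)$ has a {\em BPS quiver} (\cite{ACCERV,Ce}). The expectation of Gaiotto, Moore
and Neitzke and of Cautis and Williams can be put in the following form.

\begin{conjecture}[cf.\ {\cite{GMN}, \cite[\S1]{CW19}, \cite[\S\S1.2, 1.3]{CW23}}]
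\label{conj}
The quantum cluster monomials of the BPS quiver of $(G,N)$ are classes of simple
objects of $\shc_N$.
\end{conjecture}

This was proved for $(GL_n,0)$ in \cite{CW19} and for $(GL_2,\C^2)$ in \cite{CW23}.
Certain star-shaped quivers are treated in \cite{Liu}, and some exchange relations
for $N=0$ in simply-laced types were found in \cite{Du}. At the level of algebras,
Schrader and Shapiro identified the Coulomb branches of quiver gauge theories
without loops with quantum upper cluster $\mathcal X$-algebras (\cite{SS}).

In this paper we prove Conjecture~\ref{conj} for all Lie types and all representations.
Write $N=\bigoplus_{a\in F}N_a$ with $N_a$ irreducible, and let $-w_a$ be the highest
weight of $N_a$. Let $\al_i$ and $\al_i^\vee$ $(i\in I)$ be the simple roots and coroots.
They lie in the character lattice $P$ and the cocharacter lattice $P^\vee$ of a maximal
torus. Throughout the paper we assume that
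\begin{equation}\label{eq:hyp}
\parbox{60ex}{the $\al_i^\vee$ form part of a basis of $P^\vee$, and the $\al_i$
together with the $w_a$ form part of a basis of $P$.}
\end{equation}
This is a condition on the global form and the center of $G$ only. Indeed, let $G'$ have
simply connected derived group, maximal torus $T'$ and center $Z'$. Any representation
$N$ of $G'$ extends to $G=((G'\times T')/Z')\times(\C^\times)^F$, where the last factor
scales the summands, and $(G,N)$ satisfies \eqref{eq:hyp}. The Coulomb branch algebra of
$(G',N)$ with flavor torus $G/G'$ is the part of $\K_N$ whose degree lies in
$\pi_1(G')\subset\pi_1(G)$ (\cite[\S3]{BFN}).

The BPS quiver has vertices $i,i'$ for $i\in I$ and $a$ for $a\in F$.
With $c_{ij}=\pr{\al_i^\vee}{\al_j}$, its skew-symmetric matrix is
\begin{equation}\label{eq:B}
b_{ij}=c_{ji}-c_{ij},\quad b_{i'j}=c_{ij},\quad
b_{ia}=b_{ai'}=-\pr{\al_i^\vee}{w_a},\quad b_{i'j'}=b_{ab}=0 .
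\end{equation}
In \S\ref{ss:seed} we extend it to a quantum seed $\Seed_{G,N}$ on the lattice
$\Gamma=P^\vee\oplus P$. Let $\cA$ and $\cU$ be its quantum cluster algebra and quantum
upper cluster algebra, with frozen variables inverted. We call $N_a$ {\em minuscule}
if its weights form one orbit of the Weyl group.

\begin{maintheorem}\label{main}
There is an embedding of $\K_N$ into the quantum torus of $\Seed_{G,N}$ with the
following properties.
\begin{enumerate}[{\rm(i)}]
\item We have $\cA\subset\K_N\subset\cU$. Every quantum cluster monomial is, up to a
grading shift, the class of a real simple object of $\shc_N$.
\item If all the $N_a$ are minuscule, then $\K_N=\cU$.
\item If some $N_a$ is not minuscule, then at $q=1$ the algebra $\K_N$ lies strictly
between the classical cluster algebra and the classical upper cluster algebra.
\end{enumerate}
\end{maintheorem}

Part (ii) covers $N=0$ and all quiver gauge theories without loops. Part (i) also covers
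quivers with loops, adjoint matter, and all representations of the exceptional groups.
In case (ii) we do not decide whether $\cA=\cU$, so what we categorify there is the
upper cluster algebra. Part (iii) shows that in general neither inclusion can be an equality.

Neither of the two inputs of \cite{KKKO1,KKKO2} is available here. We replace the
construction of first mutations by a general argument: a binomial exchange relation is
forced as soon as the zero locus of a cluster variable is irreducible and reduced away
from the other variables (Theorem~\ref{th:first}). This gives $\K_N\subset\cU$.

The main difficulty is the inclusion $\cA\subset\K_N$. Each orbit of non-extremal weights
of $N$ gives a divisor on the Coulomb branch which the quiver does not record, and we
must show that no cluster variable has a pole along it. To such a weight we attach a stable
representation of the BPS quiver with a generic potential. It survives every sequence of
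mutations, and its dimension vectors bound the orders of vanishing from below
(Theorem~\ref{th:ineq}).

Several tools are adapted from earlier work. Pointed Laurent expansions of simple objects
go back to \cite{Qin,KK,KKOP}. That a maximal commuting family admits mutations
was shown in \cite{Sa}, for categories of modules already known to categorify
cluster algebras. The modules in Section~\ref{sec:quiver} belong to what Cecotti calls the
light subcategory (\cite{Ce}). Proposition~\ref{prop:val} is a form of the description of
Coulomb branches by regularity conditions in \cite{BFN,Te}.

The paper is arranged as follows. Section~1 collects the results that we quote.
Section~2 contains the general theory of mutations. In Section~3 we construct the initial
cluster on the affine Grassmannian. In Section~4 we study the representations of the BPS
quiver. Section~5 proves the main theorem.

\section{Preliminaries}

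\subsection{Quantum cluster algebras}\label{ss:cluster}
Set $\A=\Z[q^{\pm1/2},t^{\pm1}]$. A monomial $q^{m/2}t^n$ is called a {\em shift}.
Let $\ko$ be an algebraic closure of $\Q(t)$. A bar denotes the specialization
$\ko\otimes_\A-$ given by $q^{1/2}\mapsto1$. We write $[n]_+=\max(n,0)$.

Let $\Gamma$ be a lattice with a unimodular skew-symmetric form $\omega$. The quantum torus
$\T$ has the $\A$-basis $\{x^\ga\}_{\ga\in\Gamma}$, with
$x^\ga x^{\ga'}=q^{\omega(\ga,\ga')/2}x^{\ga+\ga'}$. The {\em exponents} of an element are
the $\ga$ whose coefficient is non-zero. A {\em seed} is a basis $\{e_j\}_{j\in J}$ of $\Gamma$
with a partition $J=\Jex\sqcup\Jfr$. We set $x_j=x^{e_j}$ and define $\ga_k$ and $b_{jk}$ by
\[
\omega(e_j,\ga_k)=\delta_{jk},\qquad b_{jk}=\omega(\ga_k,\ga_j),\qquad
\text{so that }\ga_k=\textstyle\sum_jb_{jk}e_j .
\]
The matrices $(\omega(e_j,e_k))$ and $(b_{jk})_{j\in J,k\in\Jex}$ form a compatible pair.
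The {\em cluster monomials} of the seed are the $x^\ga$ with $\omega(\ga,\ga_k)\ge0$ for all
$k\in\Jex$. Put $\Gamma_0=\bigoplus_{k\in\Jex}\Z\ga_k$, and write $g\preceq h$ if
$h-g\in\sum_{k\in\Jex}\Z_{\ge0}\ga_k$.

The mutation at $k\in\Jex$ replaces $x_k$ by
\[
x_k'=x^{e_k^+}+x^{e_k^-},\qquad\text{where }
e_k^\ve=-e_k+\textstyle\sum_j[-\ve b_{jk}]_+e_j .
\]
Note that $e_k^-=e_k^++\ga_k$. For either sign $\ve$, replacing $e_k$ by $e_k^\ve$ gives a
basis of $\Gamma$ whose matrices are the mutated ones. Its dual basis is given by
\begin{equation}\label{eq:mut}
\ga_k\mapsto-\ga_k,\qquad \ga_j\mapsto\ga_j+[\ve b_{kj}]_+\ga_k\quad(j\ne k).
\end{equation}
In particular, every mutated seed is again of the above form.

The algebra $\cA$ is generated by the cluster monomials of all seeds, and $\cU$ is the
intersection of their quantum tori. Let $\T_k$ be the torus of the seed mutated at $k$,
and let $\T^{(k)}$ be generated by the $x_j^{\pm1}$ with $j\neq k$. By \cite[\S5]{BZ},
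\begin{equation}\label{eq:upper}
\cA\subset\cU=\T\cap\bigcap_{k\in\Jex}\T_k,\qquad
\T\cap\T_k=\bigoplus_{n\ge0}x_k^n\,\T^{(k)}\oplus\bigoplus_{n>0}(x_k')^n\,\T^{(k)}.
\end{equation}
The same holds for the classical algebras $\cA_\cl\subset\cU_\cl\subset\bT$ (\cite{BFZ}).
Specialization is compatible with mutation.

\subsection{Koszul-perverse coherent sheaves}
Let $O=\C[[z]]$, and let $\Gr$ be the affine Grassmannian of $G$. For a dominant
$\la\in P^\vee$, let $\Gr^\la$ be the $G_O$-orbit of $z^\la$, and let $W_\la$ be the stabilizer
of $\la$ in the Weyl group $W$. The closure $\oGr^\la$ is normal and Gorenstein, with rational
singularities, and its boundary has codimension at least $2$ (\cite[\S2.1]{Zhu}).

The space $\mathcal R_{G,N}$ parametrizes pairs $(gG_O,s)$ with $s$ in the derived intersection
$N_O\cap gN_O$. Let $\iota\colon\mathcal R_{G,N}\to\Gr\times N_O$ be the inclusion and
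$\sigma\colon\Gr\to\Gr\times N_O$ the zero section. Set $\Phi=\sigma^*\iota_*$. All sheaves
are equivariant for $G_O$, for loop rotation and for the scaling of $N$.
By the graded Nakayama lemma, $\Phi$ kills no non-zero coherent complex.

On $\Gr$ we use the perverse coherent t-structure of \cite{AB}, regraded so that the Koszul
shift $[1]\langle-1\rangle$ is t-exact. Here $\langle\ \rangle$ is the twist by a scaling
character. The heart is denoted by $\shc_0$. Its simple objects are the intermediate
extensions of the irreducible equivariant vector bundles on the orbits.

\begin{theorem}[{\cite[Theorems 1.1, 1.2]{CW23}}]\label{th:CW}
The equivariant coherent derived category of $\mathcal R_{G,N}$ has a unique t-structure for
which $\Phi$ is t-exact. Its heart $\shc_N$ is a rigid monoidal abelian category of finite length
with renormalized r-matrices.
\end{theorem}

The product of $\shc_N$ is denoted by $*$. Let $q$ be the character of loop rotation and $t$ the
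class of the Koszul shift. Then $\K_N$ is the Grothendieck ring of $\shc_N$, with scalars
extended to $\A$. A {\em simple class} is a shift times the class of a simple object. Up to shifts,
the simple classes form an $\A$-basis. The formal half-integral cohomological shifts in the
definition of perversity affect the formulas below only by signs.

Fix total orders on the groups $P$ and $P^\vee$, the latter comparing first the pairing with the
sum of the positive roots. For $0\ne\phi\in\K_0$, let $\la(\phi)$ be the largest $\la$ such that $\phi$
involves a simple object with support $\oGr^\la$. Let $\lc(\phi)\in\A[P]^{W_\la}$ be the character of
its fiber at $z^\la$. We use the same notation for $\bK_0$. Induction on $\la(\phi)$ is legitimate,
since each component of $\Gr$ has finitely many orbits of bounded dimension.

Let $\Omega$ be the set of weights of the {\em dual} representation $N^*$, with multiplicities
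$m_w$. For $\la\in P^\vee$ put
\[
p_w=1+te^w,\qquad \epsilon_\la=\prod_{w\in\Omega}p_w^{\,m_w[-\pr\la w]_+}\in\ko[P].
\]
Let $D$ be the ring obtained from $\ko[P]$ by inverting $1-e^\al$ for all roots $\al$.
We use three standard facts. See \cite{BFM} and \cite[\S\S5, 6]{BFN}, and
\cite[Remark 3.9]{BFN}, \cite[\S8]{FT}, \cite{Te} for their $K$-theoretic form.

\begin{enumerate}[(F1)]
\item Every non-zero element of $\A[P]^{W_\la}$ is the leading coefficient of a class on $\oGr^\la$.
We have $\la(\phi\psi)=\la(\phi)+\la(\psi)$ and
$\lc(\phi\psi)=\pm\lc(\phi)\,\tau_{\la(\phi)}(\lc\psi)$, where $\tau_\la e^\mu=q^{\pr\la\mu}e^\mu$.
(This fixes our choice between $q$ and $q^{-1}$.)

\item Localization to the points $z^\la$ gives an embedding of rings
$\bK_0\subset D[P^\vee]^W$, written $\phi=\sum\phi_\la r^\la$. It becomes an isomorphism over
the fraction field of $\ko[P]^W$. If $\phi$ is supported on $\oGr^\la$, then $\phi_\nu=0$ for
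$\nu$ outside the convex hull of $W\la$. For $\la=\la(\phi)$, the coefficient $\phi_\la$ is
$\lc(\phi)$ times a unit of $D$.

\item The functor $\Phi$ induces embeddings of rings $\K_N\subset\K_0$ and $\bK_N\subset\bK_0$.
Every non-zero element of $\epsilon_\la\ko[P]^{W_\la}$ is the leading coefficient of an element of
$\bK_N$ supported on $\oGr^\la$. For $\phi\in\bK_N$ we have $\phi_\la\in\epsilon_\la D$ for all
$\la\in P^\vee$.
\end{enumerate}

In (F3), $\epsilon_\la$ is the Koszul class of $N_O\cap z^\la N_O$ in $N_O$. The last assertion holds
because $\mathcal R_{G,N}$ is paved by vector bundles over the Iwahori orbits, so that its fibers over the
points $z^\la$ span its torus-equivariant $K$-theory over $D$. In \cite{BFN} the homomorphism is
defined with the bundle $gN_O$ in place of $N_O$; the two versions are exchanged by
$g\mapsto g^{-1}$. By (F1) and (F3), $\K_N$ is a domain.

\subsection{Real simple objects}
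Let $\shc=\shc_N$ and $\K=\K_N$. A simple object $M$ is {\em real} if $M*M$ is simple. In that case all
its powers $M^n$ are real and simple. We use r-matrices only through the following theorem.

\begin{theorem}[{\cite[\S\S3.2, 4.1]{KKKO}, \cite[\S4]{CW19}}]\label{th:r}
Let $M$ be a real simple object and $L$ a simple object. The degrees $\Lambda(M,L)$ and
$\Lambda(L,M)$ of the r-matrices are integers with the following properties.
\begin{enumerate}[{\rm(i)}]
\item Their sum $d(M,L)$ is non-negative, and it vanishes if and only if $M*L$ is simple. In that case
we say that $M$ and $L$ commute, and $[M][L]=q^{\kappa\Lambda(M,L)}[L][M]$ for a fixed
normalizing constant $\kappa\ne0$.
\item The object $M*L$ has a simple head and a simple socle.
\item Every composition factor $S$ of $M*L$ satisfies $\Lambda(M,S)\le\Lambda(M,L)$ and
$\Lambda(S,M)\le\Lambda(L,M)$. Counted with multiplicity, only the head gives equality in the first,
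and only the socle gives equality in the second.
\end{enumerate}
\end{theorem}

Put $x=[M]$. We say that $\phi$ has {\em degree} $c$ if $x\phi=q^c\phi x$. An
{\em $M$-local simple class} is a shift of $x^{-n}[S]$, where $S$ is simple and commutes with $M$.

\begin{lemma}\label{lem:local}
\begin{enumerate}[{\rm(i)}]
\item The powers of $x$ form an Ore set, and $\K[x^{-1}]$ is graded by the degree. Up to shifts, the
$M$-local simple classes form a homogeneous $\A$-basis of it.
\item Taking the component of highest degree is a bijection from the simple classes to the $M$-local
simple classes. The same is true for the component of lowest degree.
\item An $M$-local simple class which lies in $\K$ is a simple class.
\end{enumerate}
\end{lemma}

\begin{proof}
If $d(M,L)>0$, then every composition factor $S$ of $M*L$ has $d(M,S)<d(M,L)$. Hence for $n\gg0$ all
the composition factors of $M^n*L$ commute with $M$. So for any $\phi\in\K$ we can write
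$x^n\phi=\sum\phi_c$ with $\phi_c\in\K$ of degree $c$. Then
$x^{n+1}\phi=(\sum q^c\phi_c)x$ and $\phi x^{n+1}=x\sum q^{-(n+1)c}\phi_c$. This gives the Ore conditions
and the grading. The map $S\mapsto M*S$ is injective on the simple objects commuting with $M$,
which gives the basis.

By Theorem~\ref{th:r}\,(iii), the two extreme components of $[L]$ are
\begin{equation}\label{eq:extreme}
x^{-n}[\hd(M^n*L)]\quad\text{and}\quad x^{-n}[\soc(M^n*L)]\qquad(n\gg0).
\end{equation}
Let $M^\vee$ be the dual for which $\Hom(M*L,S)=\Hom(L,M^\vee*S)$. It is real and simple, so
$S\simeq\hd(M*L)$ if and only if $L\simeq\soc(M^\vee*S)$. Thus $L\mapsto\hd(M*L)$ permutes the simple
objects. The other dual shows the same for socles. This proves (ii).

Expand a homogeneous element of $\K$ in simple classes. By (ii), their extreme components cannot cancel.
So they are all homogeneous, hence $M$-local. Now (iii) follows from (i).
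\end{proof}

Convolution with a non-zero object is exact and faithful. Therefore, if $M$ is a product of commuting real
simple objects $M_j$, a simple object commuting with $M$ commutes with each $M_j$. It follows that the
$M$-local simple classes $q$-commute with $[M_j]$ and are permuted by multiplication by $[M_j]^{\pm1}$.
The same holds with any invertible object in place of $M_j$.

\section{Monoidal seeds and their mutations}

In this section we fix a seed and an embedding of $\A$-algebras $\K\subset\T$.

\begin{definition}
The seed is {\em monoidal} if all its cluster monomials are simple classes.
\end{definition}

The frozen variables of a monoidal seed are, up to shifts, classes of invertible objects.

\subsection{Laurent expansions of simple objects}

\begin{proposition}\label{prop:pointed}
Assume that the seed is monoidal, and let $L$ be a simple object.
\begin{enumerate}[{\rm(i)}]
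\item The coefficients of $[L]\in\T$ lie in $\Z_{\ge0}[q^{\pm1/2},t^{\pm1}]$.
\item The class $[L]$ has a least exponent $g(L)$ and a greatest exponent $h(L)$ for $\preceq$. Their
coefficients are shifts.
\item Both $g$ and $h$ are bijections from the simple objects up to shift onto $\Gamma$. In particular
$\bK\subset\bT$.
\item Let $\phi$ be an element of $\K$ or of $\bK$ whose exponents lie in an interval for $\preceq$. Then the
exponents of every simple class occurring in $\phi$ lie in that interval.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\ga=\sum_{k\in\Jex}n_ke_k$ with all $n_k>0$, and let $M$ be the real simple object corresponding to $x^\ga$.
For $n\gg0$ the class of $M^n*L$ is a combination of cluster monomials. This proves (i).

The $M$-local simple classes are exactly the shifts of the monomials of $\T$. By Lemma~\ref{lem:local}, the function
$\omega(\ga,\cdot)$ attains its minimum at a single exponent of $[L]$, whose coefficient is a shift. This holds
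for all positive integers $n_k$, so the open cone of such $\ga$ meets no wall of the normal fan of the Newton
polytope. Hence that exponent does not depend on $\ga$, and it minimizes each $\omega(e_k,\cdot)$ with $k\in\Jex$.
For $j\in\Jfr$, the function $\omega(e_j,\cdot)$ is constant on the exponents, since $[L]$ $q$-commutes with $x_j$.
Maxima are treated in the same way. This proves (ii), and (iii) is Lemma~\ref{lem:local}\,(ii).

Among the $g(L)$ for $L$ occurring in $\phi$, every minimal one is an exponent of $\phi$. So is every
maximal $h(L)$. This proves (iv).
\end{proof}

\subsection{Existence of the first mutations}
For $k\in\Jex$, let $\K^{(k)}\subset\T$ and $\bK^{(k)}\subset\bT$ be obtained from $\K$ and $\bK$ by inverting the $x_j$ with
$j\ne k$. All valuations are $\Z$-valued and trivial on $\ko$.

\begin{theorem}\label{th:first}
Assume that the seed is monoidal. Assume that for each $k\in\Jex$ there is a valuation $v_k$ of $\bT$ such that
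\begin{equation}\label{eq:vk}
v_k(x_j)=\delta_{jk}\quad(j\in J),\qquad \bK^{(k)}=\{\phi\in\bT\mid v_k(\phi)\ge0\}.
\end{equation}
Then, after multiplying the $x_j$ by suitable shifts, we have $\K^{(k)}=\T\cap\T_k$ for all $k\in\Jex$. Consequently
\[
\K\subset\cU,\qquad \cU_\cl=\{\phi\in\bT\mid v_k(\phi)\ge0\text{ for all }k\in\Jex\}.
\]
\end{theorem}

\begin{proof}
Fix $k$ and set $y=x^{\ga_k}\in\T^{(k)}$. Apply Lemma~\ref{lem:local} to the object $M$ corresponding to
$\prod_{j\ne k}x_j$. An $M$-local simple class $q$-commutes with all the $x_j$ for $j\neq k$, so its exponents lie
in one coset of $\Z\ga_k$. Thus $\K^{(k)}$ and $\bK^{(k)}$ are graded by $\Gamma/\Z\ga_k$.

\smallskip\noindent
(a) We first determine $\bK^{(k)}$. There is a simple object $L$ with $g(L)=-e_k$. One graded component of its class
specializes to a non-zero element $x_k^{-1}p(y)$ of $\bK^{(k)}$, so $v_k(p(y))>0$. Since $v_k(y)=0$, there is a unique
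$c\in\ko$ with $s:=v_k(y+c)>0$, and $c\ne0$.

The ring $\K/(q^{1/2}-1)\K$ embeds in $\bT$, so it is commutative. Hence the derivation
$\phi\mapsto(x_k\phi-\phi x_k)/(q^{1/2}-1)$ preserves $\K$. Its specialization is the derivation
$x^\ga\mapsto2\omega(e_k,\ga)x_kx^\ga$, which therefore preserves $\bK^{(k)}$. It sends $x_k^{-s}(y+c)\in\bK^{(k)}$ to
$2x_k^{1-s}y$. Thus $s=1$. So if $\omega(g,\ga_k)=-n$, the component of $\bK^{(k)}$ in $g+\Z\ga_k$ is
\begin{equation}\label{eq:comp}
x^g(y+c)^{[n]_+}\ko[y^{\pm1}].
\end{equation}

\smallskip\noindent
(b) The corresponding component of $\K^{(k)}$ is a non-zero $\A[y^{\pm1}]$-submodule of $x^g\A[y^{\pm1}]$. It is free,
because $y$ and the shifts permute the $M$-local simple classes freely. Hence it is generated by a single $M$-local
simple class $\phi_g$. The two extreme coefficients of $\phi_g$ are shifts, by Proposition~\ref{prop:pointed}\,(ii).
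Comparing with \eqref{eq:comp}, we see that its extreme exponents differ by $[n]_+\ga_k$.

For $g=e_k^+$ we may therefore take $\phi_g=x^{e_k^+}+u_kx^{e_k^-}$, with a shift $u_k$. For $n>0$, the extreme exponents of
the $n$-th power of this element differ by $n\ga_k$, and its extreme coefficients are shifts. So this power generates
its component. Hence $\K^{(k)}$ is generated by $\T^{(k)}$, $x_k$ and $x^{e_k^+}+u_kx^{e_k^-}$.

\smallskip\noindent
(c) The $\ga_j$ form a basis of $\Gamma$. Choose a homomorphism $\chi$ from $\Gamma$ to the group of shifts with
$\chi(\ga_k)=u_k$ for all $k\in\Jex$, and replace $x^\ga$ by $\chi(\ga)x^\ga$. Then every $u_k$ becomes $1$, and the theorem
follows from \eqref{eq:upper}.
\end{proof}

\subsection{Successive mutations}
The first part of the next theorem is a variant of the main theorem of \cite{KKKO1}. It does not require $\K$ to be a
cluster algebra.

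\begin{theorem}\label{th:succ}
Assume that the seed is monoidal and that $\K\subset\cU$.
\begin{enumerate}[{\rm(i)}]
\item If $\cA_\cl\subset\bK$, then every seed obtained by mutations is monoidal.
\item If $\cU_\cl=\bK$, then $\K=\cU$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) It suffices to treat one mutation, say at $k$. Let $\phi$ be a cluster monomial of the new seed in which $x_k'$ has
exponent $n$. In $\T$, its extreme exponents are $g$ and $g+n\ga_k$ for some $g$ with $\omega(g,\ga_k)=-n$. Since
$0\ne\bar\phi\in\bK$, Proposition~\ref{prop:pointed}\,(iv) gives a simple object $L$ whose exponents lie between these two.
As $[L]\in\T\cap\T_k$, \eqref{eq:upper} shows that $[L]=\phi\,p(x^{\ga_k})$ for a Laurent polynomial $p$. Comparing
exponents, we see that $p$ is a constant. It is a shift by Proposition~\ref{prop:pointed}\,(ii).

(ii) Let $\phi\in\cU$. Since $\cU$ is graded by $\Gamma/\Gamma_0$, we may assume that its exponents lie in an interval.
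Let $\mathcal B$ be the finite set of simple objects, up to shift, whose exponents lie in that interval. Subtracting an
element of $\K$, we may assume that no $g(L)$ with $L\in\mathcal B$ is an exponent of $\phi$.

Suppose that $\phi\ne0$. Divide it by the largest possible power of $q^{1/2}-1$. By \eqref{eq:upper}, it stays in $\cU$.
Then $\bar\phi$ is a non-zero element of $\bK$, hence a combination of classes from $\mathcal B$. A minimal $g(L)$ occurring
in this combination is an exponent of $\bar\phi$, which is a contradiction.
\end{proof}

\section{The affine Grassmannian and Q-systems}

\subsection{The seed $\Seed_{G,N}$}\label{ss:seed}
From now on $\Gamma=P^\vee\oplus P$, with
\[
\omega\big((\la,\mu),(\la',\mu')\big)=\pr\la{\mu'}-\pr{\la'}\mu .
\]
By \eqref{eq:hyp} we can choose $\varpi_i\in P$ dual to the $\al_i^\vee$, and $\varpi_i^\vee,\eta_a\in P^\vee$ dual to the
$\al_i,w_a$. Let $\Jex=\{i,i'\mid i\in I\}\sqcup F$, and put
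\begin{equation}\label{eq:seed}
\begin{aligned}
e_i&=(\varpi_i^\vee,0),& e_{i'}&=(\varpi_i^\vee,\varpi_i),& e_a&=(\eta_a,0),\\
\ga_i&=(\al_i^\vee,\al_i),& \ga_{i'}&=(-\al_i^\vee,0),& \ga_a&=(0,w_a).
\end{aligned}
\end{equation}
For $\{e_j\}_{j\in\Jfr}$ take a basis of the lattice of pairs $(\la,\mu)$ such that $\la$ is orthogonal to all the $\al_i$ and
$w_a$, and $\mu$ is $W$-invariant. This defines $\Seed_{G,N}$. One checks at once that the $\ga_k$ in \eqref{eq:seed} are those of
\S\ref{ss:cluster}, and that $(b_{jk})$ is given by \eqref{eq:B}.

\subsection{Prime elements}
The {\em leading exponent} of $\phi\in\K_0$ is $(\la(\phi),\mu)\in\Gamma$, where $\mu$ is the largest weight in $\lc(\phi)$.
The {\em leading term} $\lt(\phi)$ consists of this exponent and its coefficient. By (F1), leading terms multiply up to sign as
monomials in a quantum torus with commutation form $\omega$. They extend to Ore localizations, and are also defined for $\bK_0$.

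A unit of $\bK_0$ has a $W$-invariant leading exponent $(\la,\mu)$. Indeed, both $\la$ and $-\la$ are dominant, and the
leading coefficient is a $W$-invariant unit of $\ko[P]$.

\begin{proposition}\label{prop:prime}
Let $\phi\in\bK_0$ be supported on $\oGr^{\varpi_i^\vee}$, with $\la(\phi)=\varpi_i^\vee$ and $\lc(\phi)$ a unit of $\ko[P]$.
Then $\phi$ is a prime element of $\bK_0$.
\end{proposition}

\begin{proof}
We first show that $\bK_0/(\phi)$ is torsion-free over $\ko[P]^W$. Let $f\psi=\phi\psi'$ with $0\neq f\in\ko[P]^W$ and $\psi\ne0$.
Then $\lc(\psi)/\lc(\phi)=\pm\lc(\psi')/f$ lies in $\ko[P]$ and is invariant under $W_{\la(\psi')}$. By (F1), subtracting a
multiple of $\phi$ from $\psi$ lowers $\la(\psi)$. By induction, $\psi\in(\phi)$.

Let $S$ be the group algebra of $P^\vee$ over the fraction field of $\ko[P]$. By (F2), it remains to show that $\phi$ is
prime in $S^W$. This holds if $\phi$ is the product of a single $W$-orbit of pairwise non-associate primes of the factorial
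ring $S$. Otherwise $\phi=f_1f_2$, where $f_1$ and $f_2$ are non-units generating $W$-stable ideals.

The Newton polytope of $\phi$ is the convex hull of $W\varpi_i^\vee$. That of $f_s$ is a Minkowski summand of it, and is
$W$-stable after a translation. So it is a translate of the convex hull of $W\nu_s$, for a dominant $\nu_s\in\Q\otimes P^\vee$,
and $\pr{\nu_1}{\al_j}+\pr{\nu_2}{\al_j}=\delta_{ij}$. Now $\pr{\nu_s}{\al_j}\al_j^\vee$ is a difference of two vertices, and
$\al_j^\vee$ is primitive in $P^\vee$. Hence $\pr{\nu_s}{\al_j}\in\Z_{\ge0}$. So one of the two polytopes is a point, and
the corresponding $f_s$ is a unit. This is a contradiction.
\end{proof}

\subsection{The quantum torus}
Let $\mathcal V$ be an equivariant vector bundle on $\oGr^\la$, placed in degree $-\frac12\dim\Gr^\la$. Since $\oGr^\la$ is
Cohen--Macaulay, its Grothendieck dual is a sheaf in the same degree. Perverse sheaves supported on the boundary lie in higher
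degrees. Hence
\begin{equation}\label{eq:IC}
\text{$\mathcal V$ is perverse, with no subobject or quotient supported on the boundary.}
\end{equation}
In particular, the shifted structure sheaf $\cO_\la$ is simple. Rationality of the singularities gives
$\cO_\la*\cO_{\la'}\simeq\cO_{\la+\la'}$. For a dominant weight $\mu$, we regard the irreducible representation $V_\mu$ as a simple
object supported at the base point.

\begin{proposition}\label{prop:torus}
There is a real simple object $M'$ of $\shc_0$ and an identification $\K_0[[M']^{-1}]=\T$ under which each $x^\ga$ is an
$M'$-local simple class with leading exponent $\ga$. Moreover $x^{(\la,0)}=[\cO_\la]$ for dominant $\la$.
\end{proposition}

\begin{proof}
Put $\varrho=\sum_i\varpi_i^\vee$ and $M=\cO_\varrho$. The map $\la\mapsto[\cO_\la]$ extends to a homomorphism
$\la\mapsto X^\la$ from $P^\vee$ to the units of $\K_0[[M]^{-1}]$. A homogeneous element with leading exponent
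$(\la,\mu)$ has degree $\pr\varrho\mu$.

Let $Z^\mu$ be the component of highest degree of $[V_\mu]$. It is an $M$-local simple class. The object $M^n*V_\mu$ is a
shifted vector bundle on $\oGr^{n\varrho}$. Its composition factors with full support have leading exponents
$(n\varrho,\mu')$, where $\mu'$ runs over the weights of $V_\mu$. By \eqref{eq:IC}, its head and socle are among them.
Hence, by \eqref{eq:extreme}, $Z^\mu$ has leading exponent $(0,\mu)$ and degree $\pr\varrho\mu$. All summands of
$V_\mu\otimes V_{\mu'}$ other than $V_{\mu+\mu'}$ have smaller highest weights. Therefore
$Z^\mu Z^{\mu'}=Z^{\mu+\mu'}$.

For $n\gg0$ there are simple objects $B_i$ with class $X^{n\varrho}Z^{\varpi_i}$. Any product of the $B_i$ and the
$\cO_{\varpi_i^\vee}$ has as its class a shift of some $X^\la Z^\mu$. So it is simple, by Lemma~\ref{lem:local}\,(iii).
Let $M'$ be the product of $M$ and all the $B_i$. In $\K_0[[M']^{-1}]$ the elements
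\[
x^{(\la,\mu)}=q^{-\pr\la\mu/2}X^\la Z^\mu
\]
are defined for all $(\la,\mu)\in\Gamma$. They are $M'$-local simple classes, and they span a copy of $\T$.

Let $\phi$ be any $M'$-local simple class. Choose $c\in\A$ and $\ga\in\Gamma$ with $\lt(\phi)=\lt(cx^\ga)$. The element $\phi$
$q$-commutes with every $x^{\ga'}$, and the powers of $q$ can be read from the leading terms. So $\phi-cx^\ga$
$q$-commutes with every $x^{\ga'}$ with the same powers. If it were non-zero, its leading exponent would again be $\ga$,
because $\omega$ is non-degenerate. This is impossible, so $\phi=cx^\ga\in\T$.
\end{proof}

\subsection{Q-systems}
It remains to see that $x_{i'}$ lies in $\K_0$. Fix $i\in I$, and put $\la=\varpi_i^\vee$ and $Y=\oGr^\la$. The open orbit of
$Y$ is an affine bundle over $G/P_i$, for a maximal parabolic subgroup $P_i$. So the class group of $Y$ is $\Z L$, where $L$
comes from the ample generator on $G/P_i$. The reflexive sheaves $\cO(L)$ and $\cO(-L)$ have equivariant structures whose
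weights at $z^\la$ are $\varpi_i$ and $-\varpi_i$ in some order. Let $Q^\pm\in\K_0$ be the class of the one with weight $\pm\varpi_i$.
The next relation is proved for $GL_n$ in \cite{CW19}; see also \cite{Du}.

\begin{lemma}\label{lem:Q}
In one of the two orders, the product of $Q^+$ and $Q^-$ equals
$u\,x^{(2\la,0)}+u'x^{(2\la-\al_i^\vee,0)}$, where $u$ and $u'$ are units of $\A$.
\end{lemma}

\begin{proof}
Let $m\colon\widetilde Y=Y\mathbin{\widetilde\times}Y\to\oGr^{2\la}$ be the convolution map. It is birational. The variety
$\widetilde Y$ is locally a product, so its singularities are rational and Gorenstein, hence canonical. Its class group is generated
by the classes $L_1$, $L_2$ coming from the two factors. An ample line bundle on $\Gr$ restricts to $rL$ on $Y$ with $r>0$,
and its pull-back by $m$ is $r(L_1+L_2)$. The canonical class $K_{\widetilde Y}$ is also a multiple of $L_1+L_2$. Thus
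$L_1$ and $L_2$ are $\Q$-Cartier, $L_1$ is nef, and $L_1-L_2-K_{\widetilde Y}$ is numerically equivalent to $2L_1$ on the fibers of $m$.
The Kawamata--Viehweg theorem \cite[Theorem 1-2-5, Remark 1-2-6]{KMM} gives
\[
R^pm_*\cO(L_1-L_2)=0\qquad(p>0).
\]

On $\Gr^\la\mathbin{\widetilde\times}\Gr^\la$, each of the two modifications defines a parabolic subgroup in the fiber of the middle
$G$-bundle. The preimage of $\Gr^{2\la}$ is the locus where they are opposite. Its complement is the pull-back of the
Schubert divisor by a smooth map. Let $E$ be the closure of this reduced divisor. Its class is $L_2+cL_1$ for some $c$,
as one sees by restricting to the second factor. On $m^{-1}(\Gr^{2\la})$ the classes $L_1$ and $L_2$ agree and have infinite
order, so $c=-1$. Thus the twisted product of $\cO(L)$ and $\cO(-L)$, which is reflexive, is the ideal sheaf of $E$ up to a
character. Comparing weights at $z^{2\la}$ shows that this character is trivial on $G$.

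The image $m(E)$ lies in the boundary of $\oGr^{2\la}$, and it contains $z^{\la+s_i\la}=z^{2\la-\al_i^\vee}$. If $\nu<2\la$ is
dominant, then $\pr{2\la-\nu}{\al_j}>0$ for some $j$ such that $\al_j^\vee$ occurs in $2\la-\nu$, and this forces $j=i$.
So the boundary is $\oGr^{2\la-\al_i^\vee}$, and it equals $m(E)$. By normality, $m_*\cO(-E)$ is its ideal sheaf.
\end{proof}

\begin{theorem}\label{th:pure}
The seed $\Seed_{G,N}$ is monoidal for the embedding $\K_0\subset\T$. The $x_i$ and $x_{i'}$ $(i\in I)$ are pairwise
non-associate prime elements of $\bK_0$, and the other $x_j$ are units.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:Q}, the Newton polytopes of $Q^+$ and $Q^-$ in $\T$ add up to a primitive segment. Hence one of them is a
unit of $\A$ times a monomial. Suppose that it is $Q^-$. Its exponent is then $(\varpi_i^\vee,-\varpi_i)$. Multiplying it by
$[B_i]$, we see that it divides a product of the $x_j$ $(j\in I)$ in $\bK_0$. These are prime by Proposition~\ref{prop:prime}.
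So $Q^-$ is a product of some of them and a unit. Then $\varpi_i$ is $W$-invariant, which is absurd.

Hence $Q^+$ is a unit of $\A$ times $x_{i'}$, and $x_{i'}\in\K_0$. The $x_a$ and the frozen variables are, up to shifts,
classes of invertible objects of $\shc_0$. So all the cluster monomials lie in $\K_0$, and they are simple classes by
Lemma~\ref{lem:local}\,(iii). Proposition~\ref{prop:prime} shows that the $x_i$ and $x_{i'}$ are prime. No two of their leading
exponents have a $W$-invariant difference, so they are non-associate.
\end{proof}

\section{The BPS quiver and its modules}\label{sec:quiver}

Call $w\in P$ an {\em inner weight} if it is antidominant and $w-w_a$ is a non-zero sum of simple roots for some $a\in F$. The
inner weights are exactly the antidominant weights of $N^*$ other than the $w_a$. This section is independent of the
previous two, apart from the definition of the seed. Its goal is the following inequality.

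\begin{theorem}\label{th:ineq}
Let $w$ be an inner weight. Every exponent $(\la,\mu)$ of every cluster variable of $\cA_\cl\subset\bT$ satisfies
$\pr\la w\ge0$.
\end{theorem}

\subsection{Mutations of stable modules}
Consider the quiver on $\Jex$ with $[b_{jk}]_+$ arrows $j\to k$. It has a non-degenerate potential over $\C$
(\cite[Corollary 7.4]{DWZ}), which we fix. A {\em module} is a finite-dimensional nilpotent representation satisfying the
Jacobian relations. The {\em class} of a module $E$ is $\sum_j(\dim E_j)\ga_j\in\Gamma_0$. Let $S_k$ be the simple module at $k$.
We use two facts from \cite{KY}; for the second, see also \cite{Mou}.

\begin{enumerate}[(Q1)]
\item For modules $E$ and $R$ there is a complex $C(E,R)$, in degrees $0$ to $3$,
\[
\bigoplus_k\Hom(E_k,R_k)\to\bigoplus_{j\to k}\Hom(E_j,R_k)\to
\bigoplus_{k\to j}\Hom(E_j,R_k)\to\bigoplus_k\Hom(E_k,R_k),
\]
whose differentials are given by universal formulas in the arrows. It has $H^0=\Hom(E,R)$, $H^1=\Ext^1(E,R)$ and
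$H^3=\Hom(R,E)^*$.

\item Let a prime refer to the quiver with potential mutated at $k$. There are equivalences of exact categories
\begin{align*}
F_k^+&\colon\{E\mid\Hom(S_k,E)=0\}\to\{E'\mid\Hom(E',S_k')=0\},\\
F_k^-&\colon\{E\mid\Hom(E,S_k)=0\}\to\{E'\mid\Hom(S_k',E')=0\}.
\end{align*}
The functor $F_k^\ve$ preserves classes, if the new simple modules are given the classes \eqref{eq:mut}.
\end{enumerate}

Let $\theta\colon\Gamma_0\to\mathbb R$ be linear. A module $E$ is {\em $\theta$-semistable} if $\theta(E)=0$ and $\theta\le0$ on its
submodules. A non-zero semistable module is {\em $\theta$-stable} if $\theta<0$ on its non-zero proper submodules.

Suppose that $\theta(\ga_k)>0$. Then the $\theta$-stable modules on the two sides lie in the source and the target of $F_k^+$.
Within these exact categories, stability can be tested on short exact sequences. Indeed, enlarging a submodule by $S_k$, or
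removing a quotient $S_k'$ from it, increases $\theta$. The case $\theta(\ga_k)<0$ is dual. Hence
\begin{equation}\label{eq:stable}
\parbox{62ex}{if $\theta(\ga_k)\neq0$ has sign $\ve$, then $F_k^\ve$ gives a bijection on $\theta$-stable modules, which
preserves classes and self-extensions.}
\end{equation}

\subsection{Modules attached to weights}
Fix $a\in F$ and a linear form $\theta_0$ such that
\begin{equation}\label{eq:theta0}
\theta_0(\ga_{i'})=-\theta_0(\ga_i)>0\quad(i\in I),\qquad\theta_0(\ga_b)=0\quad(b\in F).
\end{equation}
Let $\mathcal W$ be the abelian category of $\theta_0$-semistable modules. There are two arrows $i'\to i$. For $p\in\PP^1$, let
$R_i(p)$ be the corresponding Kronecker module of class $\ga_i+\ga_{i'}=(0,\al_i)$. It satisfies the Jacobian relations, since
they involve only paths of length at least $2$. The $R_i(p)$ and $S_a$ are simple objects of $\mathcal W$.

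We call $E\in\mathcal W$ {\em cyclic} if $\dim E_a=1$ and $S_a$ is its only simple quotient in $\mathcal W$. A morphism in
$\mathcal W$ from a cyclic module is determined by its component at $a$. Hence
\begin{equation}\label{eq:hom}
\dim\Hom(E',E)\le1\quad\text{for cyclic modules $E$ and $E'$.}
\end{equation}

\begin{lemma}\label{lem:step}
Let $E$ be a cyclic module of class $(0,w')$. Let $i\in I$, and put $n=-\pr{\al_i^\vee}{w'}$.
\begin{enumerate}[{\rm(i)}]
\item If $n\ge1$, there is a cyclic module of class $(0,w'+\al_i)$.
\item If $n\ge2$, there are two non-isomorphic such modules, or there is one with a non-split self-extension.
\end{enumerate}
\end{lemma}

\begin{proof}
In a non-split extension $0\to R_i(p)\to E'\to E\to0$, every simple quotient of $E'$ in $\mathcal W$ factors through $E$. So
$E'$ is cyclic of the required class. Different points $p$ give different composition factors in $\mathcal W$. We may therefore
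assume that $\Ext^1(E,R_i(p))\ne0$ for at most one $p$.

Let $\mathcal R$ be the family of the $R_i(p)$ over $\PP^1$, with $\mathcal R_{i'}=\cO$ and $\mathcal R_i=\cO(1)$. Then
$C=C(E,\mathcal R)$ is a complex of vector bundles. Its class in $K(\PP^1)$ is
\[
\sum_{j,k}(\dim E_j)\,b_{kj}[\mathcal R_k]=\sum_k\omega\big((0,w'),\ga_k\big)[\mathcal R_k]=n[\cO(1)]-n[\cO].
\]
We have $\Hom(E,R_i(p))=0$ for all $p$, and $\Hom(R_i(p),E)=0$ for general $p$. As $C$ has rank $0$, it is generically exact.
So its cohomology sheaves $\mathcal H^s$ are torsion. The vanishing of $H^0$ in all the fibers gives $\mathcal H^0=\mathcal H^1=0$.
Comparing degrees, we obtain
\[
\operatorname{length}\mathcal H^2=n+\operatorname{length}\mathcal H^3\ge n .
\]
Let $\pi$ be a local coordinate at a point $p$, and let $R^{(s)}=\mathcal R_p/\pi^s\mathcal R_p$. This is an indecomposable module, and
$R^{(1)}=R_i(p)$. By the universal coefficient theorem, $\Ext^1(E,R^{(s)})$ is the kernel of $\pi^s$ on $\mathcal H^2_p$. The map
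induced by $R^{(2)}\to R^{(1)}$ is multiplication by $\pi$. This proves (i), and shows that $\mathcal H^2$ is supported at a single
point $p$.

Let $n\ge2$. If $\dim\Ext^1(E,R^{(1)})\ge2$, then non-proportional classes give non-isomorphic modules, by \eqref{eq:hom}.
Otherwise $\mathcal H^2$ is generated by one element and has length at least $2$. Then the class of $E'$ lifts to
$\Ext^1(E,R^{(2)})$. Extending it linearly over $\C[\pi]/(\pi^2)$, we get an exact sequence
\[
0\to R^{(2)}\to\widetilde E\to E\otimes\C[\pi]/(\pi^2)\to0,
\]
in which $\widetilde E$ is a self-extension of $E'$. Suppose that $\widetilde E\simeq E'\oplus E'$. By \eqref{eq:hom}, the surjection onto
$E\oplus E$ is given by an invertible $2\times2$ matrix. So its kernel is $R^{(1)}\oplus R^{(1)}$, which contradicts the
indecomposability of $R^{(2)}$.
\end{proof}

\begin{proposition}\label{prop:stable}
Let $w$ be an inner weight and $\delta=(0,w)$. Every neighborhood of the linear form $\omega(\cdot,\delta)$ on $\Gamma_0$ contains a
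form $\theta$ with kernel $\Z\delta$ such that
\begin{equation}\label{eq:star}
\parbox{62ex}{there are two non-isomorphic $\theta$-stable modules of class $\delta$, or there is one with a non-split
self-extension.}
\end{equation}
\end{proposition}

\begin{proof}
We have $\omega(\ga_{i'},\delta)=-\omega(\ga_i,\delta)=-\pr{\al_i^\vee}w\ge0$ and $\omega(\ga_b,\delta)=0$. So we can choose $\theta_0$
satisfying \eqref{eq:theta0} as close to $\omega(\cdot,\delta)$ as we like. Let $a\in F$ be the index attached to $w$.

Suppose that $\beta=w-w'$ is a non-zero sum of simple roots. Some $\al_i$ occurring in $\beta$ has $\pr{\al_i^\vee}\beta>0$. Since
$w$ is antidominant, $-\pr{\al_i^\vee}{w'}\ge\pr{\al_i^\vee}\beta\ge1$. Hence, starting from $S_a$ and applying Lemma~\ref{lem:step}
repeatedly, we reach the class $\delta$. In the last step $\beta=\al_i$, so $n\ge2$ and Lemma~\ref{lem:step}\,(ii) applies.

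Let $E$ be a cyclic module of class $\delta$. A non-zero proper submodule has $\theta_0<0$ or lies in $\mathcal W$. In the second case
it vanishes at $a$, so its class is a sum of vectors $(0,\al_i)$. The coefficient of $\ga_a$ in $\delta$ is $1$, so there is a form
$\theta_1$ with $\theta_1(\delta)=0$ and $\theta_1(0,\al_i)<0$ for all $i$. If $\theta_1$ is small, then $E$ is stable for
$\theta=\theta_0+\theta_1$. If $\theta_1$ is moreover generic, then $\theta$ has kernel $\Z\delta$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:ineq}}
Let $\phi$ be a cluster variable. The assertion is clear if $\phi$ is frozen. Otherwise fix a sequence of mutations which produces it.
The exponents of $\phi$ form a finite subset of one coset of $\Gamma_0$. Choose $\theta$ as in Proposition~\ref{prop:stable} and
extend it linearly to $\Gamma$. We take it so close to $\omega(\cdot,\delta)$ on $\Gamma_0$ that an exponent of $\phi$ minimizing $\theta$
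also minimizes $\omega(\cdot,\delta)$.

We claim that the following hold for each seed in the sequence.
\begin{enumerate}[(a)]
\item The $j$-th cluster variable has a unique exponent $\tilde e_j$ minimizing $\theta$. The $\tilde e_j$ form a basis of $\Gamma$,
whose matrix $(b_{jk})$ is that of the seed.
\item Give the simple modules of the mutated quiver with potential the classes $\tilde\ga_j$ dual to the $\tilde e_j$. They form a
basis of $\Gamma_0$, and \eqref{eq:star} holds.
\end{enumerate}
This is true for the initial seed. Assume it for one seed, and mutate at $k$. If $\theta(\tilde\ga_k)=0$, then
$\tilde\ga_k=\pm\delta$, and every module of class $\delta$ is isomorphic to $S_k$. Since $S_k$ has no self-extension, this contradicts
\eqref{eq:star}. So $\theta(\tilde\ga_k)$ has a sign $\ve$.

The minimizing exponents of the two terms in the exchange relation are $\sum_j[-b_{jk}]_+\tilde e_j$ and
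$\sum_j[b_{jk}]_+\tilde e_j$. The second exceeds the first by $\tilde\ga_k$. Hence the new cluster variable has the unique minimizing
exponent $\tilde e_k^{\,\ve}$, which proves (a). The dual basis changes by \eqref{eq:mut}, so (b) follows from \eqref{eq:stable}.

Let $\phi$ be the $j$-th variable of the last seed, and let $E$ be a module of class $\delta$ for that seed. Every exponent
$(\la,\mu)$ of $\phi$ satisfies
\[
\pr\la w=\omega\big((\la,\mu),\delta\big)\ge\omega(\tilde e_j,\delta)=\dim E_j\ge0 .
\]
This proves the theorem.\qed

\section{Monoidal cluster structure on $\shc_N$}

We now use the embeddings $\K_N\subset\K_0\subset\T$ given by (F3) and Proposition~\ref{prop:torus}.

\subsection{The initial monoidal seed}

\begin{proposition}\label{prop:initial}
The seed $\Seed_{G,N}$ is monoidal for the embedding $\K_N\subset\T$.
\end{proposition}

\begin{proof}
Let $x^{(\la,\mu)}$ be a cluster monomial. By Theorem~\ref{th:pure}, it is up to shift the class of a simple object $\mathcal F$ of
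$\shc_0$ on $\oGr^\la$. The coweight $\la$ is dominant, and $\pr\la{w_a}\ge0$ for all $a$. So $\la$ is non-positive on every weight of
$N$. Hence $N_O\subset gN_O$ for all points $gG_O$ of $\oGr^\la$, and $\oGr^\la\times N_O$ is a closed subscheme of $\mathcal R_{G,N}$.

Let $\widetilde{\mathcal F}$ be the pull-back of $\mathcal F$ to this subscheme, regarded as a complex on $\mathcal R_{G,N}$. Then
$\Phi(\widetilde{\mathcal F})\simeq\mathcal F$. Since $\Phi$ is t-exact and kills no non-zero object, $\widetilde{\mathcal F}$ lies in $\shc_N$ and is simple.
\end{proof}

\subsection{Divisors on the Coulomb branch}
For $k=i$ or $i'$, let $v_k(\phi)$ be the exponent of the largest power of the prime $x_k$ dividing $\phi\in\bK_0$. It is finite for
$\phi\neq0$, because $\la(\phi)$ is always dominant. For $w\in\Omega$, define a Gauss valuation in the notation of (F2) by
\[
v_w(\phi)=\min_{\la}\big(\ord_{p_w}\phi_\la+m_w\pr\la w\big).
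\]
If $w$ is a weight of $N_a^*$, then $\pr{\eta_b}w=\delta_{ab}$. So the $p_w$ are pairwise non-associate primes of $\ko[P]$, and none of
them divides any $1-e^\al$. On $\bK_0$, the valuation $v_w$ depends only on the orbit $Ww$. We set $v_a=v_{w_a}$, and note that $m_{w_a}=1$.
All these valuations extend to $\bT$.

\begin{proposition}\label{prop:val}
\begin{enumerate}[{\rm(i)}]
\item For antidominant $w\in\Omega$ we have $v_w(x^{(\la,\mu)})=m_w\pr\la w$.
\item An element $\phi\in\bT$ lies in $\bK_N$ if and only if $v_k(\phi)\ge0$ for all $k\in\Jex$ and $v_w(\phi)\ge0$ for all inner
weights $w$.
\item The valuations $v_k$ $(k\in\Jex)$ satisfy \eqref{eq:vk} for $\K=\K_N$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) It suffices to treat the $x_j$. Each is supported on some $\oGr^\la$ and has a unit as its leading coefficient. On the convex hull of
$W\la$, the function $\pr\cdot w$ is minimal at $\la$. So the formula follows from (F2).

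(ii) By Theorem~\ref{th:pure}, the conditions for $k=i,i'$ say that $\phi\in\bK_0$. For such $\phi$, the other conditions say that
$\phi_\la\in\epsilon_\la D$ for all $\la$. This holds on $\bK_N$, by (F3). Conversely, it implies that $\epsilon_{\la(\phi)}$ divides $\lc(\phi)$ in
$\ko[P]$. The quotient is invariant under $W_{\la(\phi)}$. By (F3), we can lower $\la(\phi)$ by subtracting an element of $\bK_N$, and we conclude
by induction.

(iii) The equality $v_k(x_j)=\delta_{jk}$ follows from (i) and Theorem~\ref{th:pure}. So $v_k\ge0$ on $\bK_N^{(k)}$. Let
$w=w_a+\sum n_i\al_i$ be an inner weight. By (i), $v_w$ is non-negative on all the $x_j$. It is positive on $x_a$, and also on $x_i$ whenever
$n_i>0$. Thus every valuation in (ii) other than $v_k$ is positive on $\prod_{j\ne k}x_j$. If $v_k(\phi)\ge0$, multiplying $\phi$ by a large
power of this product gives an element of $\bK_N$.
\end{proof}

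\subsection{Proof of Main Theorem~\ref{main}}
By Propositions~\ref{prop:initial} and \ref{prop:val}, Theorem~\ref{th:first} applies. After rescaling the $x_j$ by shifts, we get
$\K_N\subset\cU$ and
\begin{equation}\label{eq:final}
\bK_N=\{\phi\in\cU_\cl\mid v_w(\phi)\ge0\text{ for all inner weights }w\}.
\end{equation}

(i) Let $\phi$ be a classical cluster variable and $w$ an inner weight. By Theorem~\ref{th:ineq} and Proposition~\ref{prop:val}\,(i), $v_w$ is
non-negative on every monomial of $\phi$. Hence $v_w(\phi)\ge0$, and $\cA_\cl\subset\bK_N$. By Theorem~\ref{th:succ}\,(i), every quantum
cluster monomial is a simple class. The corresponding object is real, because the square is again a cluster monomial. In particular
$\cA\subset\K_N$.

(ii) If all the $N_a$ are minuscule, there is no inner weight. Then $\bK_N=\cU_\cl$ by \eqref{eq:final}, and Theorem~\ref{th:succ}\,(ii)
gives $\K_N=\cU$.

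(iii) Let $w$ be an inner weight of $N_a^*$. The element $x_a^{-1}\prod_{w'\in Ww_a}p_{w'}$ of $\bK_0$ has $v_k\ge0$ for all $k\in\Jex$, while
$v_w=-m_w$. So it lies in $\cU_\cl$ but not in $\bK_N$. By Proposition~\ref{prop:pointed}, there is a simple object $L$ with
$g(L)=-e_a=(-\eta_a,0)$. Since $\pr{-\eta_a}w=-1$, Theorem~\ref{th:ineq} shows that its class does not lie in $\cA_\cl$.\qed

\medskip
Since every seed is monoidal, Proposition~\ref{prop:pointed} applies to all of them. We obtain the following description of the
canonical basis of the Coulomb branch.

\begin{corollary}
Consider any seed obtained from $\Seed_{G,N}$ by mutations.
\begin{enumerate}[{\rm(i)}]
\item The class of every simple Koszul-perverse coherent sheaf is a Laurent polynomial in the cluster variables, with coefficients in
$\Z_{\ge0}[q^{\pm1/2},t^{\pm1}]$.
\item Taking the least exponent is a bijection from the simple objects of $\shc_N$, up to shift, onto the lattice of the seed.
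\item Let $M_k$ and $M_k'$ be the simple objects corresponding to $x_k$ and $x_k'$. Then $M_k*M_k'$ is a non-split extension of the two simple
objects given by the terms of the exchange relation.
\item The cluster torus is an open subset of the Coulomb branch $\operatorname{Spec}\bK_N$.
\end{enumerate}
\end{corollary}

\begin{proof}
Parts (i) and (ii) are Proposition~\ref{prop:pointed}. The product in (iii) has length two by the exchange relation, and it has a simple head by
Theorem~\ref{th:r}. For (iv), inverting the cluster variables in $\bK_N$ gives the Laurent polynomial ring of the seed.
\end{proof}

\end{document}
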